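# The Lévy transformation mixes polynomially, and its small values are Poisson

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Lévy transformation $T:B\mapsto\int\operatorname{sgn}(B)\,dB$ is the basic example of a gauge symmetry of Brownian motion. It was recently proved to be exact. We prove that it loses memory at a polynomial rate, and no faster than $1/n$. We prove that the values $(T^kB)_1$, $k<n$, are equidistributed near zero down to the optimal scale $1/n$, and that at this scale they converge to a Poisson process. This establishes the hitting-time condition proposed by Prokaj and identifies the limit law.

## 1. Introduction

Albeverio, De Vecchi, Morando and Ugolini [1] study *gauge transformations*, which act on the increments of a semimartingale by a predictable group element. For continuous processes, invariance under all predictable rotations leads to representations of de Finetti type [12, 4]. What invariance under a *single* gauge transformation implies depends on its ergodic properties. The classical case is the Lévy transformation
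$$(TB)_t=\int_0^t\operatorname{sgn}(B_s)\,dB_s,$$
the one-dimensional form of the passage to the radial frame in [1, §3].

Let $B$ be a standard Brownian motion, and put
$$B^k=T^kB,\qquad Z_n(t)=\min_{0\le k<n}|B^k_t|,\qquad Z_n=Z_n(1).$$

**Previous results.** The ergodicity of $T$ was a long-standing problem [16].

- Dubins and Smorodinsky [6] showed that a discrete analogue is Bernoulli.
- Dubins, Émery and Yor [5] linked the problem to Ocone martingales.
- Malric proved that the zeros of the iterates are dense [9] and that almost every orbit is dense [10]; see also [3].
- Prokaj [13, 14] gave sufficient conditions for mixing and exactness. One is the tightness of $(nZ_n)$, which he left open.
- Ling [8] verified a weaker condition of Prokaj, namely $\liminf Z_{n+1}/Z_n<1$, and so proved that $T$ is exact.

Ling's theorem is the strongest known, and it is qualitative. To my knowledge, neither a rate of mixing nor an upper bound of the right order for $Z_n$ was known.

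**New results.** Throughout, $c,C$ denote positive absolute constants that may change from line to line, and $p_v$ is the centred Gaussian density with variance $v$. There is an absolute $\alpha\in(0,1)$ for which the following hold.

**Theorem 1 (polynomial exactness).** *Let $\tau_n$ be the infimum of $E\sup_{t\le1}|B_t-W_t|$ over Brownian motions $W$ independent of $B^n$, defined on an extension of the probability space. Then*
$$c/n\le\tau_n\le Cn^{-\alpha}.$$
*In particular, $|\operatorname{Cov}(F(B),G(B^n))|\le C\operatorname{Lip}(F)\|G\|_\infty n^{-\alpha}$ for every Lipschitz $F$ on $C[0,1]$ and every bounded measurable $G$.*

**Theorem 2 (local law).** *For $n\ge1$ and $0<\sigma\le1$,*
$$E\Big|\frac1n\sum_{k<n}p_{\sigma^2}(B_1^k)-p_{1+\sigma^2}(0)\Big|\le C(n\sigma)^{-\alpha},\qquad P(Z_n>\sigma)\le C(n\sigma)^{-\alpha}.$$

Thus $(nZ_n)$ is tight. The scale is optimal, since $P(Z_n\le\sigma)\le n\sigma$.

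**Theorem 3 (Poisson law).** *The point process $\sum_{k\ge0}\delta_{(k/n,\,nB_1^k)}$ converges in law to a Poisson process on $[0,\infty)\times\mathbb R$ with constant intensity $(2\pi)^{-1/2}$. In particular,*
$$P(nZ_n>y)\longrightarrow e^{-y\sqrt{2/\pi}}\qquad(y>0).$$

Theorem 1 also gives a stable de Finetti theorem for one gauge transformation.

**Corollary 4.** *Let $M=\beta_{\langle M\rangle}$ be a continuous local martingale with $M_0=0$ and $\langle M\rangle_\infty=\infty$, where $\beta$ is its Dambis–Dubins–Schwarz Brownian motion. Suppose the laws of $M$ and $\int\operatorname{sgn}(M)\,dM$ are within $\epsilon\in(0,1]$ in total variation. Then, for every $1$-Lipschitz $F:C[0,1]\to[-1,1]$,*
$$E\big|E[F(\beta)\mid\langle M\rangle]-EF(\beta)\big|\le C\epsilon^{\alpha/4}.$$

I do not determine the best $\alpha$, and I do not prove a central limit theorem or the Bernoulli property.

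**Method and credit.** Reversing the last excursion of an iterate produces an exact cancellation when the earlier iterates are far from zero. This idea is Prokaj's [13]. We show that such an opportunity fails to occur only with polynomially small probability. The new ingredient is a counting argument on the binary tree formed by the last zeros of the iterates (§4), which works uniformly at all scales. The nested intervals of §3 and the heights in Lemma 5(d) are close to constructions in [8]. No result of [8, 9, 10] is used, so we also obtain a new proof of exactness.

## 2. Last zeros

We call the index $k$ a *level*. Let $(\mathcal F_t)$ be the filtration of $B$, let $\mathcal G_k=\sigma(B^k)$, and put $h_k(t)=\prod_{j<k}\operatorname{sgn}B^j_t$. Then $dB^k=h_k\,dB$, and the sequence $(B^k)$ is stationary. With $L^k$ the local time of $B^k$ at zero,
$$B^{k+1}=|B^k|-L^k,\qquad L^k_t=-\min_{[0,t]}B^{k+1}.\tag{1}$$
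Hence $\mathcal G_{k+1}=\sigma(|B^k|)$. We constantly use the following consequence of (1).

**(P)** *If none of the levels $j,\dots,k-1$ vanishes inside an interval, then the increments of $B^k$ there are those of $B^j$, multiplied by the product of the signs of these levels.*

Fix $t>0$. The pathwise statements below hold almost surely for each $t$, and hence $dt\otimes P$-almost everywhere. Define:

- $g_k=g_k(t)$, the last zero of $B^k$ in $[0,t]$;
- $\varepsilon_k=\operatorname{sgn}B^k_t$;
- $e_k=(|B^k_{g_k+u}|)_{0\le u\le t-g_k}$, the last incomplete excursion;
- $H_k=H_k(t)=\max e_k$, its height.

The times $g_k$ are distinct. Indeed, by (1), $g_k$ is a local minimum of $B^{k+1}$. A local extremum of a Brownian motion is never a zero, so by (P) it is also a local extremum of the next level. Thus no level above $k$ vanishes at $g_k$.

When they exist, put
$$k^-=\max\{j<k:g_j>g_k\},\qquad k^+=\min\{j>k:g_j>g_k\}.$$

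Let $s_0(k)=g_k$. Let $s_{l+1}(k)$ maximize $|B^k-B^k_{s_l(k)}|$ on $[s_l(k),t]$, and call the maximum $H_k^{(l)}$. These times are alternately maxima and minima, and they increase to $t$. The number $H_k^{(l)}$ is the range of $B^k$ on $[s_l(k),t]$, and $H_k^{(0)}=H_k$. If $j^+$ exists, define the *defect*
$$d(j)=\#\{l\ge1:s_l(j)<g_{j^+}\}.$$

**Lemma 5.**

(a) *If $j=k^-$, then $s_l(j)=s_{l+1}(k)$ and $H_j^{(l)}=H_k^{(l+1)}$ for all $l\ge0$.*

(b) *If $k=j^+$, then $H_k<H_j$, and $s_1(k),s_2(k),\dots$ are exactly the $s_l(j)$ that exceed $g_k$. If $d(j)=0$, then $H_j=|B^j_{g_k}|+H_k$.*

(c) *For given $k$ and $d$, at most one $j$ satisfies $j^+=k$ and $d(j)=d$.*

(d) *Fix $j$, and list the levels $k$ with $k^-=j$, if any, as $j_1<j_2<\cdots$. Thus $j_1=j+1$ and $j_{p+1}=j_p^+$. Let $V=B^{j+1}+L^j_t$, which is nonnegative on $[0,t]$ and equals $|B^j|$ on $[g_j,t]$. Then*
$$\varepsilon_{j_p}B^{j_p}=H_{j_p}-V$$
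*on $[g_{j_{p-1}},t]$, or on $[0,t]$ if $p=1$. Every $i\in(j_p,j_p^+)$ satisfies $|B^i|=|V-z|$ on $[g_{j_p},t]$ for some $z\notin[0,H_{j_p}]$.*

*Proof.* (a) By (P), $B^{j+1}=\pm|B^k|+\text{const}$ on $[g_k,t]$. Its minimum is attained at $g_j>g_k$, so the sign is negative and $g_j=s_1(k)$. Hence $|B^j|=H_k-|B^k|$ on $[g_j,t]$.

(b) On $[g_j,t]$ we have $|B^k|=\big||B^j|-z\big|$, where $z=|B^j_{g_k}|\in(0,H_j)$. So $H_k<H_j$. Choose $l$ with $s_l(j)<g_k<s_{l+1}(j)$. After $g_k$, the path $|B^j|$ stays on one side of $z$. At $s_{l+1}(j)$ it attains an extremum over $[s_l(j),t]$. Therefore $s_1(k)=s_{l+1}(j)$, and the later terms agree too. If $l=0$, this extremum is $H_j$, so $H_k=H_j-z$.

(c) Suppose $j<j'$ and $j^+=j'^+=k$. Then $j$ is obtained from $j'$ by $p\ge1$ applications of $i\mapsto i^-$. By (a), $d(j')=d(j)+p$.

(d) The path $B^{j+1}=V-L^j_t$ is negative at $g_j>g_{j_1}$, which gives the formula for $p=1$. Suppose it holds for $p$. Then $V$ maps $[g_{j_p},t]$ onto $[0,H_{j_p}]$. By (P), each $i\in(j_p,j_p^+]$ has $B^i=\pm(V-z)$ there. If $i<j_p^+$, this path has no zero there, so $z\notin[0,H_{j_p}]$. If $i=j_{p+1}$, it has a zero there, but none in $[g_j,t]$. Since $V_{g_j}=0$, we get $z>0$, $\varepsilon_iB^i=z-V$ and $H_i=z$. ∎

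Let
$$\mathcal E_k=\mathcal G_{k+1}\vee\sigma(B^j_{\cdot\wedge g_k}:j\ge0).$$

**Lemma 6.** *The sign $\varepsilon_k$ is uniform and independent of $\mathcal E_k$.*

*Proof.* For $q<t$, let $D_q$ be the first zero of $B^k$ after $q$. The process $B^k_{D_q+\cdot}$ is a Brownian motion independent of $\mathcal F_{D_q}$. Reversing its sign preserves $|B^k|$, and it reverses $\varepsilon_k$ on $\{q<g_k\}$. So $E[\varepsilon_k1_{\{q<g_k\}}Y]=0$ for every bounded $\mathcal F_q\vee\mathcal G_{k+1}$-measurable $Y$.

Take $Y=1_{\{g_k\le q+2^{-p}\}}\,G\,\Phi$, where $G$ is bounded and $\mathcal G_{k+1}$-measurable, and $\Phi$ is a bounded continuous function of finitely many paths $B^j_{\cdot\wedge q}$. Sum over $q\in2^{-p}\mathbb N_0$ and let $p\to\infty$. ∎

Let $\mathbf n$ be the Itô measure of $|B|$, so that $\mathbf n(\max>x)=1/x$. Define a measure on incomplete excursions by
$$\mathbf m=\int_0^\infty\mathbf n(e|_{[0,u]}\in\cdot\,,\ \text{lifetime}>u)\,du.$$
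The last-exit formula [16, Ch. XII] states that, for predictable $\Xi_u(\pm,e)\ge0$,
$$\int_0^\infty E\,\Xi_{g_k}(\varepsilon_k,e_k)\,dt=E\int_0^\infty dL^k_u\ \frac12\sum_\pm\int\Xi_u(\pm,e)\,\mathbf m(de).\tag{2}$$
The Green function of $(0,w)$ gives
$$\mathbf m(H<w,\ \text{endpoint}\in dx)=2(1-x/w)^+dx,\qquad \mathbf m(H<w)=w.\tag{3}$$
Write $\mathbf m_w=\mathbf m(\,\cdot\mid H<w)$. Under $\mathbf m_w$, the height is uniform on $(0,w)$.

Let $\mu=dt\otimes P$ on $(0,1]\times\Omega$. For $r>0$ and integers $J\ge1$,
$$\mu(H_k<r)\le r,\qquad\mu\big(H_k<r,\ H_k^{(3J)}\ge r4^{-J}\big)\le r2^{-J}.\tag{4}$$

The first bound follows from (2), (3) and $EL^k_1\le1$. For the second, recall that an excursion evolves as a killed Brownian motion after reaching any positive height. Its distance below its running maximum is then a reflecting Brownian motion whose local time is the increase of that maximum. Apply the last-exit formula to this process. Under $\mathbf m$, the pair $(H,\ H-e(s_1+\cdot))$ has distribution
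$$\frac{dx}{x}\,\mathbf m(de';H(e')<x)=dx\,\mathbf m_x(de').$$
Thus, under $\mathbf m_r$, the ratio $H^{(l)}/r$ is a product of $l+1$ independent uniform variables. Markov's inequality and (2) give the second bound.

## 3. Cancellation and the cut chain

### Cancellation events

Fix $\rho>0$ and a *base level* $b$. Define random sets of times $S^b_k$, $k\ge b$, recursively:
$$t\in S_k^b\iff H_k(t)<\rho\wedge\min_{b\le j<k}|B^j_{g_k(t)}|\quad\text{and}\quad g_k(t)\notin S^b_j\ \text{ for }b\le j<k.$$
An empty minimum is infinite. We also write $S_k^b$ for the event $\{t\in S^b_k\}$. It belongs to $\mathcal E_k$.

On $S_k^b$, no level in $[b,k)$ vanishes on $[g_k,t]$. Indeed, by (P), up to the first such zero these levels would move by at most $H_k$. Consequently, on $S^b_k$,
$$h_b(t)h_{k+1}(t)=\varepsilon_k\prod_{b\le j<k}\operatorname{sgn}B^j_{g_k},\qquad \operatorname*{range}_{[g_k,t]}B^b<\rho.\tag{5}$$
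By Lemma 6,
$$E\big[1_{S_k^b}\,h_b(t)h_{k+1}(t)\,Y\big]=0\quad\text{for bounded $\mathcal E_k$-measurable }Y.\tag{6}$$

For fixed $b$, these events are disjoint. If $t\in S_j^b\cap S_k^b$ with $j<k$, then $g_j<g_k$. This implies $g_k\in S_j^b$, contradicting the definition of $S_k^b$.

We now show that one of these events usually occurs. By stationarity, take $b=0$ for the rest of this section.

### The cut chain

Fix $r>0$. Let $Q$ be the normalized restriction of $dt\otimes P$, on $(0,\infty)\times\Omega$, to $\{g_0\le1,\ H_0<r\}$. By (2),
$$\mu(\,\cdot\cap\{H_0<r\})\le rQ.$$

Let $\kappa_k$ be the level in $[0,k]$ whose last zero is latest, and put $\gamma_k=g_{\kappa_k}$. Levels with $\kappa_k=k$ are *records*. They are $0,0^+,0^{++},\dots$.

Define widths $w_k$, starting from $w_0=r$. By (P), on $[\gamma_k,t]$ we have
$$|B^{k+1}|=\big||B^{\kappa_k}|-z\big|,$$
where $z$ is determined by the paths up to $\gamma_k$. If $z\notin(0,w_k)$, put $w_{k+1}=w_k$. Otherwise call $k+1$ a *cut*, put $x=z/w_k$, and use the following table. The last column is justified in Lemma 7.

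| Outcome | Condition | $\kappa_{k+1}$ | $w_{k+1}/w_k$ | Probability |
|---|---|---|---|---|
| miss | $H_{\kappa_k}<z$ | $\kappa_k$ | $x$ | $x$ |
| up | $e_{\kappa_k}$ ends above $z$ | $k+1$ | $1-x$ | $(1-x)^2$ |
| down | $e_{\kappa_k}$ hits $z$ and ends below it | $k+1$ | $x$ | $x(1-x)$ |

By induction, $H_{\kappa_k}<w_k$, and every $j\le k$ satisfies
$$|B^j|=\big||B^{\kappa_k}|-z_j\big|\ \text{ on }[\gamma_k,t]\quad\text{for some }z_j\notin(0,w_k).\tag{7}$$
Indeed, a cut retains one of the two parts of $(0,w_k)$ and measures it from the position at the latest zero. Every record other than $0$ is a cut.

Let $\mathcal H_0=\sigma(g_0,B_{\cdot\wedge g_0},\varepsilon_0)$. Form $\mathcal H_{k+1}$ by adding to $\mathcal H_k$ the outcome and, if $z$ is hit, the part of $e_{\kappa_k}$ up to its last visit to $z$. Thus $\mathcal H_k$ determines $\kappa_k$, $w_k$, $\varepsilon_{\kappa_k}$ and all paths up to $\gamma_k$. In particular it determines the next value of $z$.

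**Lemma 7.** *Under $Q$, given $\mathcal H_k$, the path $e_{\kappa_k}$ has law $\mathbf m_{w_k}$. The outcomes have the conditional probabilities in the table. If $k+1$ is a cut and $w_k\le\rho$, there is an $\mathcal H_{k+1}$-measurable event, called a win, which implies $\bigcup_{j\le k+1}S_j^0$ and has conditional probability at least $\min(x,1-x)^2$.*

*Proof.* The first claim for $k=0$ is (2). Assume it for $k$. By (3), a miss has probability $x$ and leaves the law $\mathbf m_z$.

If $z$ is hit, apply the last-exit formula at $z$. Given the path up to its last visit to $z$, the remainder is $z\pm e'$. The two signs carry weights proportional to $\mathbf m(de';H<w_k-z)$ and $\mathbf m(de';H<z)$. By (3), their conditional probabilities are $1-x$ and $x$. This proves the table and the induction step.

It remains to select one winning outcome, up or down, using only $\mathcal H_k$ and the path up to $g_{k+1}$.

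Suppose $g_{k+1}\in S_j^0$ for some $j\le k$. On $[g_{k+1},t]$ we have $|B^j|=|B^j_{g_{k+1}}|\pm|B^{k+1}|$, with opposite signs for the two outcomes. Select the outcome giving the minus sign. Then $H_j(t)=H_j(g_{k+1})$, so $t\in S_j^0$.

Otherwise, select an outcome with the smaller new width. By (7),
$$H_{k+1}<\min(z,w_k-z)\le\rho\wedge\min_{j\le k}|B^j_{g_{k+1}}|,$$
so $t\in S^0_{k+1}$.

The win has probability at least $(1-x)\min(x,1-x)$. ∎

From now on, for an integer $J\ge1$, we take
$$\rho=r2^{-J},\qquad\delta=r4^{-J}.$$
Let $q_0=0$, and let $q_1<q_2<\cdots$ be the cuts.

**Lemma 8.** *For every integer $A\ge1$ there are $c_A,C_A>0$, independent of $r$ and $J$, such that*
$$Q\Big(\exists\,l\le AJ:\ q_l<\infty,\ H_{\kappa_{q_l}}<\delta,\ t\notin\bigcup_{j\le q_l}S_j^0\Big)\le C_A2^{-c_AJ}.$$

*Proof.* At a cut, write $R=w_{k+1}/w_k$ and $y=\min(x,1-x)$. The table gives
$$Q[R^{-1/2}-1\mid\mathcal H_k]=\sqrt x+(1-x)^{3/2}+(1-x)\sqrt x-1\le2\sqrt y.$$
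For $0<\theta\le1/4$, concavity gives $R^{-\theta}\le1+2\theta(R^{-1/2}-1)$. Hence $Q[R^{-\theta}\mid\mathcal H_k]\le2$. If $w_k\le\rho$, Lemma 7 also gives
$$Q[R^{-\theta};\text{no win}\mid\mathcal H_k]\le1+4\theta\sqrt y-y^2\le1+3\theta^{4/3}=:\lambda.$$

Let $U_l$ be the event that $q_l<\infty$ and no win has occurred up to $q_l$. Put
$$a_l=Q\big[(\rho/w_{q_l})^\theta;\ U_l,\ w_{q_l}\le\rho\big].$$
Then $a_0=0$. Splitting according to whether $w_{q_l}\le\rho$ gives $a_{l+1}\le\lambda a_l+2$. Thus $a_l\le2l\lambda^l$. The height is conditionally uniform, so
$$Q(U_l,\ H_{\kappa_{q_l}}<\delta)=Q[1\wedge(\delta/w_{q_l});U_l]\le2^{-\theta J}(1+2l\lambda^l).$$
Choose $\theta$ so small that $\lambda^A\le2^{\theta/2}$, and sum over $l\le AJ$. ∎

## 4. Most cut chains are short

Lemma 8 applies when the chain reaches a small height within $O(J)$ cuts. We show that this holds for most base levels.

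Call a pair of levels $j<k$ *tight* if no level in $[j,k)$ vanishes on $[g_k,t]$ and $|B^j_{g_k}|<H_k$. By Lemma 5(b),
$$k=j^+,\quad d(j)=0,\quad H_j<2H_k\quad\Longrightarrow\quad(j,k)\text{ is tight}.\tag{8}$$

For fixed $t$ and $k$,
$$P\big(\text{some }(j,k)\text{ is tight}\mid\mathcal G_{k+1}\big)\le\tfrac12.\tag{9}$$
To see this, let $j^*$ be the largest $j<k$ with $|B^j_{g_k}|<H_k$. It is $\mathcal E_k$-measurable. If any $(j,k)$ is tight, so is $(j^*,k)$. In that case, on $[g_k,t]$,
$$|B^{j^*}|=|B^{j^*}_{g_k}|+\varepsilon_k\eta|B^k|,\qquad\eta=\prod_{j^*<i<k}\operatorname{sgn}B^i_{g_k}.$$
Positivity forces $\varepsilon_k=\eta$, and Lemma 6 gives (9).

For integers $A\ge D\ge1$, an *$(A,D)$-chain* is a sequence of levels $i_0<\dots<i_{AJ}$ such that:

1. each consecutive pair satisfies $i_{l+1}=i_l^+$ (first kind) or $i_l=i_{l+1}^-$ (second kind);
2. at most $DJ$ consecutive pairs are not tight;
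3. the defects $d(i_l)$ of the pairs of the first kind sum to at most $DJ$.

**Lemma 9.** *For every $D$ there is $A=A(D)$ such that, for all $t,k,J$, the conditional expected number of $(A,D)$-chains ending at $k$, given $\mathcal G_{k+1}$, is at most $2^{-J}$.*

*Proof.* Describe a chain by three data: a set of $DJ$ positions containing all non-tight pairs, the kinds at these positions, and the defects. Pairs of the second kind are never tight, so there are at most
$$\binom{AJ}{DJ}2^{DJ}\binom{AJ+DJ}{DJ}$$
descriptions.

Fix a description. By Lemma 5(c), each $i_{l+1}$ admits at most one $i_l$. The requirements on a pair $(j,j')$ involve only the paths $|B^i|$ with $i\ge j$, so they are $\mathcal G_{j+1}$-measurable. Sum first over $i_0$, conditioning on $\mathcal G_{i_1+1}$, then over $i_1$, and so on. By (9), each pair required to be tight contributes a factor at most $1/2$. Every other pair contributes at most $1$.

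The total is at most $[4e^2(A+D)^2]^{DJ}2^{-AJ}$, which is at most $2^{-J}$ for large $A$. ∎

Fix the absolute constants
$$A_1=A(5),\qquad D_2=2A_1+3,\qquad A_2=A(D_2),\qquad K=A_2+3.$$

Consider the levels in $[0,n)$. Call $k$ *small* if $H_k<\delta$. Let $\bar b$ be the first small level above $b$, with $\bar b=n$ if there is none.

Call $b$ *regular* if $\delta\le H_b<r$, if $H_b^{(3J)}<\delta$, and if the cut chain based at $b$ has fewer than $A_2J$ cuts in $(b,\bar b)$.

Call $b$ *good* if it is regular, if $\bar b<n$, and if $S_k^b$ occurs for some $k\le\bar b$.

**Proposition 10.** *There is an absolute $c_0\in(0,1]$ such that, for all $n,J\ge1$ and $r>0$,*
$$\sum_{b<n}\mu(H_b<r,\ b\text{ is not good})\le C\big(nr2^{-c_0J}+2^{KJ}\big).\tag{10}$$
*Moreover, each level belongs to $(b,\bar b]$ for at most $2^{KJ}$ good levels $b$.*

*Proof.* By (4), discarding the $b$ with $H_b<\delta$ or $H_b^{(3J)}\ge\delta$ costs at most $2nr2^{-J}$. Consider a remaining $b$ with $H_b<r$.

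*Step 1: there are usually few records.* Let $b=k_0<\dots<k_F$ be the records below $\bar b$ in the chain based at $b$. Their heights decrease within $[\delta,r)$.

By Lemma 5(b), $\sum_{i<F}d(k_i)$ counts the $l\ge1$ with $s_l(b)<g_{k_F}$. For such $l$, (P) gives $H_b^{(l)}\ge H_{k_F}\ge\delta$. Hence
$$\sum_{i<F}d(k_i)\le3J.\tag{11}$$
At most $2J$ steps reduce the height by a factor of two or more. By (8), at most $5J$ steps are not tight.

If $F\ge A_1J$, then $b$ therefore starts an $(A_1,5)$-chain ending at some $k<n$ with $H_k<r$. By Lemma 9 and (4), the $\mu$-expected number of such $b$ is at most $nr2^{-J}$. Discard them.

*Step 2: there are usually few cuts.* Let $j$ be a record. By Lemma 5(d), the missed cuts between $j$ and $j^+$ are exactly the $j_p$ with $H_{j_p}<w_j$. They form a final segment of the list $(j_p)$, and they satisfy $w_{j_p}=H_{j_p}$.

List $b$ and the cuts in $(b,\bar b)$ in increasing order. There are four cases for a consecutive pair.

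- Two records form a pair of the first kind.
- A record followed by a miss forms a pair of the second kind.
- Two misses form a pair of the first kind with defect $0$, because $s_1(j_p)=g_j>g_{j_{p+1}}$.
- The last miss after $j$, followed by $j^+$, forms a pair of the first kind. Its defect is $d(j)+1$, by Lemma 5(a).

At most $2A_1J$ pairs involve a record. The widths at the misses decrease within $[\delta,r)$. So, by (8), all but $2J$ pairs of misses are tight. By (11), the total defect is at most $(A_1+3)J$.

If there are at least $A_2J$ cuts, then $b$ starts an $(A_2,D_2)$-chain ending at some $k<n$ with $H_k<r$. Discarding these $b$ again costs at most $nr2^{-J}$. Every remaining $b$ is regular.

*Step 3: few regular levels lie between consecutive small levels.* Call a maximal interval of non-small levels a *stretch*. Form its Cartesian tree [17]. The root is the level with the largest $g_k$, and the two subtrees are built recursively from the levels below and above it.

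The ancestors of $b$ are the levels $b^+,b^{++},\dots$ and $b^-,b^{--},\dots$ that lie in the stretch. A regular $b$ has fewer than $A_2J$ ancestors of the first type. It has fewer than $3J$ of the second type, since by Lemma 5(a) the $l$-th has height $H_b^{(l)}$.

A binary tree has fewer than $2^{KJ}$ vertices of depth less than $KJ$. So each stretch contains at most $2^{KJ}$ regular levels. This proves the last assertion. It also shows that at most $2^{KJ}$ regular levels have $\bar b=n$.

*Step 4: conclusion.* Let $b$ be regular with $\bar b<n$. Then $\bar b$ is a record for the base $b$. Otherwise $\bar b^-$ would lie in $[b,\bar b)$ and would be small, by Lemma 5(a).

Thus $\bar b$ is one of the first $A_2J$ cuts, and its height is below $\delta$. By Lemma 8, the $\mu$-measure of the event that such a $b$ is not good is at most $Cr2^{-cJ}$. Summing over $b$ gives (10). ∎

## 5. Proofs of Theorem 1 and Corollary 4

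**Upper bound.** We may assume $n$ is large. Take $J=\lfloor(\log_2n)/(2K)\rfloor$ and $r=2^{c_0J/2}$, and put $S=\bigcup_{k<n}S_k^0$. By stationarity, $\mu(H_0<r,\ S^c)$ is at most each summand in (10). Also $\mu(H_0\ge r)\le C/r$. Hence, for an absolute $a>0$,
$$\mu(S^c)+\rho\le Cn^{-a}.\tag{12}$$

Fix $0\le s<t\le1$, and let $\mathcal A_s=\mathcal F_s\vee\mathcal G_n$. Let $G$ be $\mathcal A_s$-measurable with $|G|\le1$. We estimate $E[h_n(t)e^{i\theta(B_t-B_s)}G]$.

On $S_k^0\cap\{g_k>s\}$, with $k<n$, replace $B_t$ by $B_{g_k}$. By (5), this changes the integrand by at most $|\theta|\rho$. The resulting expectation vanishes by (6), because $G1_{\{g_k>s\}}$ and $h_{k+1}(t)h_n(t)$ are $\mathcal E_k$-measurable.

On $\bigcup_k(S_k^0\cap\{g_k\le s\})$ we have $|B_t-B_s|<\rho$. This has probability at most $\rho/\sqrt{t-s}$. Taking the supremum over $G$ and integrating, we obtain from (12)
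$$\int_s^1E\big|E[h_n(t)e^{i\theta(B_t-B_s)}\mid\mathcal A_s]\big|\,dt\le C(1+|\theta|)n^{-a}.\tag{13}$$

We now project a stochastic integral, as in [14]. Let $m\ge1$ be an integer, $u=s+1/m\le1$ and $X=B_u-B_s$. Itô's formula gives
$$e^{i\theta X}-e^{-\theta^2/2m}=i\theta\int_s^ue^{i\theta(B_t-B_s)-\theta^2(u-t)/2}\,dB_t.$$
Every $G\in L^2(\mathcal A_s)$ has a representation $E[G\mid\mathcal F_s]+\int_s^\infty v_t\,dB_t^n$, with $v_t$ measurable for $\mathcal A_s$. Since $d\langle B,B^n\rangle=h_n\,dt$, the Itô isometry, Cauchy–Schwarz and (13) give
$$\big\|E[e^{i\theta X}\mid\mathcal A_s]-e^{-\theta^2/2m}\big\|_2\le C|\theta|(1+|\theta|)^{1/2}n^{-a/2}.$$

Let $\Gamma$ be the conditional distribution function of $X$ given $\mathcal A_s$, and let $\Gamma_0$ be that of $N(0,1/m)$. Esseen's smoothing inequality, with cutoff $n^{a/5}$, yields
$$E\|\Gamma-\Gamma_0\|_\infty\le C\sqrt m\,n^{-a/5}.$$
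Since $EX^2\le1$, we have $E\int|\Gamma-\Gamma_0|\le2R\,E\|\Gamma-\Gamma_0\|_\infty+C/R$ for every $R>0$. Optimizing gives
$$E\int|\Gamma-\Gamma_0|\le Cm^{1/4}n^{-a/10}.$$

Apply the conditional quantile coupling to each increment $X_i=B_{i/m}-B_{(i-1)/m}$, using a fresh uniform variable to split atoms. This produces $Y_i\sim N(0,1/m)$ with $E|X_i-Y_i|\le Cm^{1/4}n^{-a/10}$. Each $Y_i$ is independent of the $\sigma$-field generated by $\mathcal A_{(i-1)/m}$ and the earlier uniform variables. So $Y_1,\dots,Y_m$ and $B^n$ are mutually independent.

Interpolate the partial sums of the $Y_i$ by independent Brownian bridges. The result is a Brownian motion $W$ independent of $B^n$, with
$$E\sup_{t\le1}|B_t-W_t|\le Cm^{5/4}n^{-a/10}+C\sqrt{\log(2m)/m}.$$
Taking $m=\lceil n^{a/25}\rceil$ proves the upper bound. The covariance bound follows by replacing $F(B)$ with $F(W)$.

**Lower bound.** Let $W$ be independent of $B^n$, and let $\Delta$ denote the increment over $[1-v,1]$. The event $\big||\Delta W|-|\Delta B^n|\big|\ge\sqrt v$ has an absolute probability $p>0$.

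By the arcsine law, the probability that some level below $n$ vanishes on $[1-v,1]$ is at most $n\sqrt v$. If none vanishes, then $|\Delta B|=|\Delta B^n|$. Taking $\sqrt v=p/(2n)$ gives $2E\sup|B-W|\ge p^2/(4n)$. ∎

**Proof of Corollary 4.** The transformed martingale has the same bracket as $M$, and its Brownian motion is $T\beta$. So the law of $(T^k\beta,\langle M\rangle)$ is within $k\epsilon$ of that of $(\beta,\langle M\rangle)$.

When testing against functions of $\langle M\rangle$ bounded by $1$, we may therefore replace $F(\beta)$ by $n^{-1}\sum_{k<n}F(T^k\beta)$ at a cost $Cn\epsilon$. By Theorem 1, this average has variance at most $Cn^{-\alpha}$. Take $n=\lceil\epsilon^{-1/2}\rceil$. ∎

## 6. Proof of Theorem 2

Let $\chi(x)=xe^{-x^2/2}$ and
$$f(v)=E\Big|\sum_{k<n}h_k(1)\chi(B_1^k/v)\Big|.$$

**Lemma 11.** *For $1/n\le v\le1$,*
$$\int_v^\infty f(x)\frac{2v^2}{x^3}\,dx\le C(nv)^{1-c}.$$

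*Proof.* Put $N=nv$ and
$$\xi_k=h_k(t)\chi(B^k_t/v),\qquad\Sigma_k=\sum_{k\le j<n}\xi_j.$$
By Brownian scaling, the left side equals $\int|\Sigma_0|\,d\mu$.

Choose $\psi(x)=Ce^{-x^2/4}$ so that $|\chi(x+u)|+|\chi'(x+u)|\le\psi(x)$ for $|u|\le1$. Put $\psi_k=\psi(B^k_t/v)$. Then $\int\sum_{k<n}\psi_k\,d\mu\le CN$, so we may assume $N$ is large. Take
$$J=\lfloor(\log_2N)/(4K)\rfloor,\qquad r=v2^{c_0J/2},$$
so that $\rho/v\le2^{-J/2}$.

For $\Phi(x)=\sqrt{N+x^2}$, we have $|\Phi'|\le1$ and $|\Phi''|\le N^{-1/2}$. Telescoping from $\Sigma_n=0$ gives
$$|\Sigma_0|\le\sqrt N+\sum_{b<n}\Phi'(\Sigma_{b+1})\xi_b+N^{-1/2}\sum_{b<n}\psi_b.$$
Compare the $b$-th term of the middle sum with
$$Y_b=\sum_{b\le k<n}1_{S^b_k}\,\Phi'(\Sigma_{k+1})\,h_b(t)\,\chi(B^b_{g_k}/v).$$
The function $\Phi'$ is odd, and $h_{k+1}(t)\Sigma_{k+1}$ is $\mathcal G_{k+1}$-measurable. So $EY_b=0$ by (6).

By (5), the error $|\Phi'(\Sigma_{b+1})\xi_b-Y_b|$ is always at most $2\psi_b$. We sum and integrate it in three cases.

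- If $b$ is good, the error is at most $(\rho/v)\psi_b+N^{-1/2}\sum_{b<j\le\bar b}\psi_j$. By the last assertion of Proposition 10, the total is at most $CN(2^{-J/2}+2^{KJ}N^{-1/2})$.
- If $H_b<r$ and $b$ is not good, (10) bounds the total by $C(N2^{-c_0J/2}+2^{KJ})$.
- If $H_b\ge r$, then (2) and (3) bound the total by $Cn\int_0^\infty\psi(x/v)(x/r)\,dx\le CN2^{-c_0J/2}$.

Since $2^{KJ}$ is of order $N^{1/4}$, the lemma follows. ∎

To prove Theorem 2, we may assume $n\sigma\ge1$. Let $t_*=1+\sigma^2$, and consider the bounded positive martingale
$$M_s=\frac1n\sum_{k<n}p_{t_*-s}(B^k_s),\qquad0\le s\le1.$$
With $y_k=B^k_s/\sqrt{t_*-s}$, put
$$\Lambda=\sum_{k<n}e^{-y_k^2/2},\qquad\Lambda'=\sum_{k<n}|y_k|^3e^{-y_k^2/2},\qquad\Sigma=\sum_{k<n}h_k(s)\chi(y_k).$$
Itô's formula and localization give
$$E\Big[M_1\log\frac{M_1}{M_0}\Big]=\frac12E\int_0^1\frac{d\langle M\rangle_s}{M_s}=C\int_0^1\frac{E[\Sigma^2/\Lambda]}{n(t_*-s)^{3/2}}\,ds.$$
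Hölder's inequality gives $|\Sigma|^3\le\Lambda^2\Lambda'$. Hence $E[\Sigma^2/\Lambda]\le(E|\Sigma|\,E\Lambda')^{1/2}$.

Substitute $v^2=(t_*-s)/s$. By scaling, $E|\Sigma|=f(v)$ and $E\Lambda'\le Cn(v\wedge1)$. The entropy is therefore at most
$$C\int_\sigma^\infty\Big(\frac{f(v)(v\wedge1)}n\Big)^{1/2}\frac{dv}{v^2\sqrt{1+v^2}}.$$
By Lemma 11 and Cauchy–Schwarz, an interval $[v,2v]$ with $\sigma\le v\le1$ contributes at most $C(nv)^{-c}$. The interval $[1,\infty)$ contributes at most $Cn^{-c}$. Summing dyadically bounds the entropy by $C(n\sigma)^{-c}$. Pinsker's inequality gives the first assertion.

For the second, let $1/n\le x\le1$ and take $\sigma=x/\sqrt{nx}$. Then
$$E[M_1;Z_n>x]\le E[p_{\sigma^2}(B_1);|B_1|>x]\le e^{-nx/2}.$$
So $M_0P(Z_n>x)\le E|M_1-M_0|+e^{-nx/2}\le C(nx)^{-c}$. ∎

## 7. Proof of Theorem 3

We show that, given the earlier values, $B^{k+1}_1$ is spread over a scale much larger than $1/n$. Theorem 2 then identifies the compensator.

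**Step 1: a level near zero has few companions.** Let $N_t=\#\{j<n:|B^j_t|\le1/n\}$. We claim that
$$\lim_{m\to\infty}\limsup_{n\to\infty}\sup_{0<a\le1/n}\frac1{na}\sum_{k<n}\mu(|B^k_t|\le a,\ N_t>m)=0.\tag{14}$$
At a fixed $t$, the corresponding quantity is at most $t^{-1/2}$. So it suffices to prove the claim for fixed $t$.

Put $\sigma=\sqrt m/n$, $u=t-\sigma^2$ and $y_j=B^j_u/\sigma$. In the filtration enlarged by $B^k_t$, the process $B^k$ is a Brownian motion plus the bridge drift $(B^k_t-B^k_s)/(t-s)$; see [15, Ch. VI]. Since $dB^j=h_jh_k\,dB^k$, Minkowski's inequality gives
$$E[(B^j_t-B^j_u)^2\mid\mathcal F_u,B^k_t]^{1/2}\le|B^k_t-B^k_u|+3\sigma.$$
On $\{|B_t^k|\le a\}$, Chebyshev's inequality now yields
$$E[N_t\mid\mathcal F_u,B^k_t]\le C(1+y_k^2)\Theta,\qquad\Theta=\sum_{j<n}(1+y_j^2)^{-1}.$$
Also $(1+y_k^2)P(|B^k_t|\le a\mid\mathcal F_u)\le Ca\,p_{2\sigma^2}(B^k_u)$. So the quantity to be estimated is at most
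$$C\,E\Big[\Big(1\wedge\frac\Theta m\Big)\frac1n\sum_{k<n}p_{2\sigma^2}(B^k_u)\Big].$$
For large $n$ we have $E\Theta\le C_t\sqrt m$. By Theorem 2 and scaling, the last display is at most $C_t(m^{-\alpha/2}+m^{-1/2})$. This proves (14).

**Step 2: lower levels are usually away from zero when level $k$ vanishes.** With $Z_0=\infty$, we claim that
$$\lim_{\eta\downarrow0}\limsup_{n\to\infty}\frac1n\sum_{k<n}E\int_0^{1/2}1_{\{Z_k(u)\le\eta/n\}}\,dL^k_u=0.\tag{15}$$

Put $a=\eta/n$. If $Z_k(g_k)\le a<H_k$, then (P) shows that one value of $\varepsilon_k$, determined at time $g_k$, forces $k^-$ to exist. For small $a$, (3) and scaling give $\mathbf m(a<H<2a,\ \text{duration}\le1/2)\ge a/2$. By (2), the average in (15) is therefore at most
$$\frac4{na}\sum_{k<n}\mu(H_k<2a,\ k^-\text{ exists}).\tag{16}$$

For $0<x<y\le1$, call $k$ *$(x,y)$-exposed* if $H_k<x$ and, going backwards from $g_k$, the path $\varepsilon_kB^k$ reaches the value $x-y$ or time $0$ before it reaches $x$.

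A Brownian motion started at or below zero accumulates mean local time $2x$ at zero before hitting $x$. Its mean number of downcrossings of $[x-y,x]$ by time $1$ is at most $C/y$. Hence (2) gives
$$\mu(k\text{ is $(x,y)$-exposed})\le Cx^2/y.\tag{17}$$

Suppose $H_k<x$, that $j=k^-$ exists, and that $k$ is not $(x,y)$-exposed. In Lemma 5(d), write $k=j_p$. The path $\varepsilon_kB^k$ is at most $H_k<x$ on the interval specified there. So $p\ge2$, and its value $H_k-H_{j_{p-1}}$ at time $g_{j_{p-1}}$ exceeds $x-y$. Thus $k'=j_{p-1}$ satisfies
$$k'^+=k,\qquad k'^-=j,\qquad H_{k'}<y.$$

Fix $m$, and set $x_0=2a$ and $x_{i+1}=m^2x_i^2/a$. If $\eta$ is small enough, depending only on $m$, then $x_m\le1/n$. Start from a level $k$ counted in (16), and iterate $k\mapsto k'$ with the successive parameters $(x_i,x_{i+1})$.

Either we obtain $m+1$ levels of height below $1/n$, so that $N_t>m$, or we stop at an $(x_i,x_{i+1})$-exposed level for some $i<m$. That level and $i$ determine $k$. By (17), the second alternative contributes at most $C/m$ to (16). Together with (14), this proves (15).

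**Step 3: smoothing.** Let $X^k=(B^0,\dots,B^k)$. This is a time-homogeneous strong Markov process, being the solution of a triangular system driven by $B$. Let $\Delta_k(y)$ be the total variation distance between the laws of
$$(X^k_{1/2},L^k_{1/2})\quad\text{and}\quad(X^k_{1/2},L^k_{1/2}+y).$$
We claim that, for every $R>0$,
$$\frac1n\sum_{k<n}\sup_{|y|\le R/n}\Delta_k(y)\longrightarrow0.\tag{18}$$

Put $a=\eta/n$ and define successive *sessions*. A session starts at the first time after the previous one when $B^k=0$ and $Z_k\ge a$. It ends when $|B^k|=a/2$. No lower level vanishes during a session. So the final state of $X^k$ depends only on its initial state and on the exit sign.

The duration and the local time of a session are jointly independent of its exit sign and of the past. Remove the first $m$ sessions, together with their local time, and call the resulting process $(\widetilde X,\widetilde L)$. By the strong Markov property, it is independent of the total duration and local time $(\zeta,\ell)$ of these sessions. For sessions that never occur, we use independent copies in forming $(\zeta,\ell)$.

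Let $U$ be the event that $m$ sessions finish by time $1/2$. It is determined by $\zeta$ and the shortened process, with the removal times marked. On $U$,
$$(X^k_{1/2},L^k_{1/2})=(\widetilde X_{1/2-\zeta},\ \widetilde L_{1/2-\zeta}+\ell).$$
Consequently,
$$\Delta_k(y)\le P(U^c)+d_{\rm TV}\big((\zeta,\ell),(\zeta,\ell+y)\big).$$

The vector $(\zeta/a^2,\ell/a)$ is a sum of $m$ independent copies of a fixed vector with finite variance. That vector has a density: its local time is exponential, and its duration includes an independent three-dimensional Bessel hitting time. The central limit theorem holds in total variation for such sums [2, §19]. So, for fixed $\eta$, the last distance tends to zero as $m\to\infty$, uniformly in $n$, $k$ and $|y|\le R/n$.

On $U^c$,
$$L^k_{1/2}\le\ell+\int_0^{1/2}1_{\{Z_k(u)\le a\}}\,dL^k_u.$$
Here $E\ell=ma/2$, while $L^k_{1/2}$ is positive and has a law independent of $k$. Let $n\to\infty$, then $m\to\infty$, then $\eta\downarrow0$. By (15), we obtain (18).

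**Step 4: the compensator.** Let $\mathcal K_k=\sigma(X_1^k)$, and fix a bounded interval $I$ and $u>0$. For measurable $G$ with $|G|\le1$, the Markov property gives
$$E\big[G(X^k_1)1_{\{nB_1^{k+1}\in I+y\}}\big]=E\,\Psi(X^k_{1/2},L^k_{1/2}+y/n).$$
The function $\Psi$ does not depend on $y$. It satisfies $|\Psi|\le C|I|/n$, because the increment of $B^{k+1}$ over $[1/2,1]$ is Gaussian from every starting state. Hence
$$E\big|P(nB^{k+1}_1\in I\mid\mathcal K_k)-P(nB_1^{k+1}\in I+y\mid\mathcal K_k)\big|\le\frac{C|I|}n\Delta_k(y/n).$$

Sum over $k<un$ and integrate against $p_{R^2}(y)\,dy$. By (18) and dominated convergence, for each fixed $R$,
$$\sum_{k<un}P(nB_1^{k+1}\in I\mid\mathcal K_k)-\sum_{k<un}E\big[(1_I*p_{R^2})(nB_1^{k+1})\mid\mathcal K_k\big]\longrightarrow0\quad\text{in }L^1.$$

The density of $nB_1^{k+1}$ is at most $1/n$. So we can make two changes in the second sum, with $L^1$ errors tending to zero as $R\to\infty$, uniformly in large $n$:

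- replace $1_I*p_{R^2}$ by $|I|p_{R^2}$, since their distance in $L^1(\mathbb R)$ tends to zero;
- remove the conditioning, since the difference is a martingale with variance $O(1/R)$.

By Theorem 2 with $\sigma=R/n$, the remaining sum satisfies
$$\sum_{k<un}p_{R^2}(nB_1^{k+1})=\frac u{\sqrt{2\pi}}+O(R^{-\alpha})+o(1)\quad\text{in }L^1.$$
Letting $n\to\infty$ and then $R\to\infty$ gives
$$\sum_{k<un}P(nB_1^{k+1}\in I\mid\mathcal K_k)\longrightarrow\frac{u|I|}{\sqrt{2\pi}}\quad\text{in probability}.$$

The limit is continuous in $u$, so the largest summand also tends to zero in probability. These two properties, for all $u$ and $I$, imply convergence of the adapted point process to the Poisson process with the limiting intensity [7, Theorem 3.1, applied to the reciprocals]. ∎

## References

1. S. Albeverio, F. C. De Vecchi, P. Morando, S. Ugolini, *Random transformations and invariance of semimartingales on Lie groups*, arXiv:1812.11066.
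2. R. N. Bhattacharya, R. Ranga Rao, *Normal Approximation and Asymptotic Expansions*, Wiley, 1976.
3. J. Brossard, C. Leuridan, *Densité des orbites des trajectoires browniennes sous l'action de la transformation de Lévy*, Ann. Inst. H. Poincaré Probab. Statist. 48 (2012), 477–517.
4. F. C. De Vecchi, *A de Finetti-type theorem for random-rotation-invariant continuous semimartingales*, arXiv:1712.08374.
5. L. E. Dubins, M. Émery, M. Yor, *On the Lévy transformation of Brownian motions and continuous martingales*, Sém. Probab. XXVII (1993), 122–132.
6. L. E. Dubins, M. Smorodinsky, *The modified, discrete Lévy transformation is Bernoulli*, Sém. Probab. XXVI (1992), 157–161.
7. R. Durrett, S. I. Resnick, *Functional limit theorems for dependent variables*, Ann. Probab. 6 (1978), 829–846.
8. Z. Ling, *The Brownian Lévy transformation is exact*, arXiv:2611.34609.
9. M. Malric, *Densité des zéros des transformés de Lévy itérés d'un mouvement brownien*, C. R. Acad. Sci. Paris 336 (2003), 499–504.
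10. M. Malric, *Density of paths of iterated Lévy transforms of Brownian motion*, ESAIM Probab. Stat. 16 (2012), 399–424.
11. J. Neveu, J. Pitman, *Renewal property of the extrema and tree property of the excursion of a one-dimensional Brownian motion*, Sém. Probab. XXIII (1989). Background for the alternating extrema of §2.
12. D. Ocone, *A symmetry characterization of conditionally independent increment martingales*, Barcelona Seminar on Stochastic Analysis, Birkhäuser, 1993.
13. V. Prokaj, *Some sufficient conditions for the ergodicity of the Lévy transformation*, arXiv:1206.2485.
14. V. Prokaj, *On the exactness of the Lévy-transformation*, arXiv:1407.2974.
15. P. Protter, *Stochastic Integration and Differential Equations*, 2nd ed., Springer, 2004.
16. D. Revuz, M. Yor, *Continuous Martingales and Brownian Motion*, 3rd ed., Springer, 1999.
17. J. Vuillemin, *A unifying look at data structures*, Comm. ACM 23 (1980), 229–239.
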